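\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cu}{\operatorname{curl}}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\Ea}{\mathcal E_{\rm ac}}
\newcommand{\Ew}{\mathcal E_{\rm w}}

\begin{document}

\title[Optimal rate of the incompressible limit]{Trapped sound and the optimal rate of the incompressible limit of non-isentropic ideal flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Incompressible limit, non-isentropic, general initial data, convergence rate, trapping}

\begin{abstract}
We show that the incompressible limit of the non-isentropic Euler and ideal magnetohydrodynamic equations in $\R^3$ has no algebraic rate. There are smooth initial data, independent of the Mach number $\e$ and with compactly supported entropy, for which the convergence is slower than any power of $\e$, even in the sense of distributions. For Euler flows with data in $H^s$, $s$ large, the optimal rates are $|\log\e|^{-s}$ for the sound waves and $|\log\e|^{-2s}$ for the weak convergence of the velocity. The main step is to prove that a trapped sound wave survives the nonlinear evolution for a time of order one, although it deforms the medium that traps it.
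\end{abstract}
\maketitle

\section{Introduction}

We ask how fast an ideal fluid in $\R^3$, with large entropy variations and general initial data, becomes incompressible as the Mach number $\e$ tends to zero. Write the pressure as $e^{\e q}$ and put $D_t=\partial_t+u\cdot\nabla$. For a polytropic gas with exponent $\gamma>1$, the scaled ideal magnetohydrodynamic (MHD) equations are
\begin{equation}\label{mhd}
\begin{aligned}
&\gamma^{-1}D_tq+\e^{-1}\dv u=0,\qquad D_tS=0,\\
&e^{(\e q-S)/\gamma}D_tu+\e^{-1}e^{\e q}\nabla q=\cu H\times H,\\
&\partial_tH=\cu(u\times H),\qquad \dv H=0.
\end{aligned}
\end{equation}
Here $u$ is the velocity, $S$ the entropy and $H$ the magnetic field. For $H=0$ these are the non-isentropic Euler equations.

Decompose $u=v+e^{S/\gamma}\nabla\varphi$ with $\dv v=0$. We call $v$ the incompressible part and $(q,u-v)$ the acoustic part. Formally the acoustic part disappears as $\e\to0$, and $(S,v,H)$ approaches the solution of
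\begin{equation}\label{lim}
\begin{aligned}
&e^{-\bar S/\gamma}(\partial_t\bar v+\bar v\cdot\nabla\bar v)+\nabla\pi=\cu\bar H\times\bar H,\qquad \dv\bar v=0,\\
&\partial_t\bar H=\cu(\bar v\times\bar H),\qquad \partial_t\bar S+\bar v\cdot\nabla\bar S=0,
\end{aligned}
\end{equation}
with initial data $(S,v,H)|_{t=0}$.

Let us recall what is known. Well-prepared data were treated by Klainerman and Majda \cite{KM} and Schochet \cite{S86}. For isentropic flows with general data, sound obeys a wave equation with constant coefficients, and dispersion bounds the error by a positive power of $\e$; see \cite{U,DG,Da}. Algebraic rates also hold for viscous flows with small data \cite{LNW}.

For large entropy variations the basic result is due to M\'etivier and Schochet \cite{MS01}. If $s>5/2$ is an integer and the data of the Euler equations are bounded in $H^s$, the solutions exist and remain bounded in $H^s$ on an interval $[0,T]$ independent of $\e$. If the data converge and the entropy decays suitably, the solutions converge to that of \eqref{lim}. This approach was carried over to exterior domains and to the Navier--Stokes equations by Alazard \cite{A05,A06}, to ideal MHD by Jiang, Ju and Li \cite{JJL}, and to MHD with a conducting wall by Ju, Wang and Zhang \cite{JWZ}. In all these works the decay of sound comes from a defect measure argument, which gives no rate.

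Our aim is to show that the algebraic rates are lost in this setting, and to find the rates that replace them. The reason is that the entropy acts as a refractive index and can trap sound. For linear waves in a \emph{fixed} medium, local energy decays logarithmically \cite{Bu,Sh}, and quasimodes show that this is optimal \cite{Ra,Ke}.

The linear theory does not settle the question for \eqref{mhd}. The medium moves with the flow, and a trapped wave exerts a force on it; this force was computed for confined flows in \cite{MS03,BDGL,DrG}. A wave of amplitude $A$ changes the medium by about $A^2$ in unit time, whereas the medium can be regarded as fixed only if it changes by $o(\e)$. Quasimodes alone therefore give lower bounds that are powers of $\e$.

We use cylindrical coordinates $(r,\theta,x_3)$ and put $y=(r,x_3)$. ``Gevrey'' means Gevrey of order two. We say that $S_*$ \emph{has a stable circular ray} if
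\begin{itemize}
\item $S_*$ is Gevrey, compactly supported and independent of $\theta$;
\item $e^{S_*/\gamma}/r^2$ has a nondegenerate local minimum at a point $y_*$ with $r_*>0$;
\item the ratio of the larger to the smaller eigenvalue of its Hessian at $y_*$ is not the square of an odd integer.
\end{itemize}
Fix a Gevrey function $h$, independent of $\theta$, such that $h-1$ has compact support and $h\asymp\min\{1,|y-y_*|^2\}$. Set
\[
S^\kappa=S_*+\gamma\kappa(h-1).
\]
Let $G_n$ be the group generated by $\theta\mapsto\theta+2\pi/n$ and $\theta\mapsto-\theta$. Given $n_0$, let $X^s$ be the set of $G_{n_0}$-invariant functions in the closed unit ball of $H^s$. Let $X^\infty=X^4\cap\bigcap_jH^j$, with the topology of $\bigcap_jH^j$. For a ball $B$ and a vector field $\Psi\in C_c^\infty$, we measure the errors by
\[
\Ea(\e)=\|(q,u-v)\|_{L^2((0,T)\times B)},\qquad
\Ew(\e)=\Big|\int_0^T\!\!\int(u-\bar v)\cdot\Psi\,dx\,dt\Big|.
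\]
The main result is the following.

\begin{thm}\label{main}
Let $S_*$ have a stable circular ray. There are $\kappa_0>0$ and integers $n_0,s_0$ such that, for almost every $\kappa\in(0,\kappa_0)$, the following holds for some $B$ and $\Psi$. Let $s\ge s_0$ be an integer or $s=\infty$. Consider \eqref{mhd} with data
\[
(S,q,u,H)|_{t=0}=(S^\kappa,q_0,0,0),\qquad q_0\in X^s,
\]
and let $T\in(0,1]$ be a common existence time given by \cite{MS01}.

{\rm(i)} Let $0<\mu(\e)=o(|\log\e|^{-s})$. If $s=\infty$, this is required for every finite exponent. Then for all $q_0$ in a dense $G_\delta$ subset of $X^s$,
\[
\limsup_{\e\to0}\ \min\Big\{\frac{\Ea(\e)}{\mu(\e)},\frac{\Ew(\e)}{\mu(\e)^2}\Big\}=\infty .
\]
In particular, there is a fixed smooth datum for which neither error is $O(\e^\beta)$ for any $\beta>0$.

{\rm(ii)} If $s<\infty$, there is $c>0$ such that for every small $\e$ some $q_0\in X^s\cap C_c^\infty$ gives $\Ea\ge c|\log\e|^{-s}$ and $\Ew\ge c|\log\e|^{-2s}$.
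\end{thm}

Both exponents are exact, as the following complement shows.

\begin{thm}\label{upper}
Let $s\ge4$ be an integer and $H=0$. Suppose that the solutions of \eqref{mhd} and \eqref{lim} are bounded by $M$ in $H^s$ on $[0,T]$, and that $S|_{t=0}$ vanishes for $|x|\ge M$. Then, for small $\e$,
\[
\Ea\le C|\log\e|^{-s},\qquad \Ew\le C|\log\e|^{-2s},\qquad C=C(s,\gamma,M,T,B,\Psi).
\]
\end{thm}

We outline the proof of Theorem \ref{main}. To a given datum we add a standing wave of amplitude $A$ and angular frequency $m\sim|\log\e|$ on the circular ray. The given datum radiates away, but it breaks the symmetry of the medium by $O(\e)$. The standing wave builds a grating of size $A^2\gg\e$. This grating is $G_{2m}$-invariant, so it does not open the trap, and we follow the trapped mode of the moving medium.

The danger is a feedback loop. An asymmetry of the medium scatters sound, with a coupling of size $1/\e$. The scattered sound beats with the trapped wave and drives more asymmetry. We show that the asymmetry stays of size $\e$, up to logarithms. This needs a local smoothing estimate near the trapped frequency and its double, which we prove for almost every $\kappa$. The loop closes with no power of $\e$ to spare, so we also propagate $m$ derivatives, to make losses of derivatives harmless. A category argument then produces fixed data.

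\begin{rem}
Let $g$ be a compactly supported Gevrey function on $\R^2$ that equals $2y_1+4y_1^2+y_2^2$ near the origin. For large $R$, the profile $S_*=\gamma R^{-1}g(r-R,x_3)$ has a stable circular ray, and $\|S_*\|_{H^s}=O(R^{-1/2})$. So the algebraic rates of the isentropic theory are destroyed by entropies that are arbitrarily small in $H^s$.
\end{rem}

\begin{rem}
The size of the sound allowed in \cite{MS01,JJL} cannot be increased by any power of $\e$. Take $s=\infty$, $\mu=\exp(-|\log\e|^{1/2})$ and $q_0$ as in (i), and let $0<\alpha<1$. The solution with Mach number $\e$ and data $(S^\kappa,\e^{-\alpha}q_0,0,0)$ is obtained from the one with Mach number $\e^{1-\alpha}$ by multiplying $(q,u)$ and the time by $\e^{-\alpha}$. Its incompressible part vanishes initially, yet $\sup_{t\le T\e^\alpha}|\int v\cdot\Psi|$ is unbounded as $\e\to0$ (use \eqref{xi} below). For constant entropy, $v$ would vanish identically.
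\end{rem}

\begin{rem}
The examples have $H=0$, so they are lower bounds for both the Euler and the MHD equations. They use the symmetry of the entropy, and we make no claim about generic non-symmetric entropies. We have not tried to minimize $s_0$.
\end{rem}

\emph{Notation.} The norms of $L^2$ and $H^j$ are $\|\cdot\|$ and $\|\cdot\|_j$, and $B_\rho=\{|x|<\rho\}$. We write $f\preceq g$ if $f\le m^Cg$ for large $m$, with $C$ independent of $\e$, $A$ and $s_0$. We write $f=O_*(\sigma)$ if $\|f\|_j\preceq\sigma$ for each fixed $j$. Only finitely many $j$ are used, and $s_0$ is chosen last, larger than a fixed multiple of all the exponents $C$.

Section 2 studies the acoustic operator. Section 3 contains the uniform estimates and the persistence of the trapped wave. The two theorems are deduced in Section 4.

\section{The acoustic operator}

From now on $H=0$. We replace $\e$ by $\sqrt\gamma\,\e$, which only changes constants, and define
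\[
b=e^{S/\gamma},\qquad \varrho=1/b,\qquad 1+(\gamma-1)\e P=\exp\big((\gamma-1)\e q/\sqrt\gamma\big).
\]
Then $P=q/\sqrt\gamma+O(\e)$, and $U=(P,u)$ solves
\begin{equation}\label{sys}
\partial_tU+\e^{-1}\A_bU=N(U,U),\qquad D_tb=0,
\end{equation}
where
\[
\A_bU=(\dv u,\,b\nabla P),\qquad
N(U,\tilde U)=-\big(u\cdot\nabla\tilde P+(\gamma-1)P\dv\tilde u,\ u\cdot\nabla\tilde u\big).
\]
The operator $\A_b$ is skew-adjoint for $\langle U,\tilde U\rangle_b=\int P\tilde P+\varrho\,u\cdot\tilde u$. We put $\LL_b=-\dv(b\nabla\,\cdot)$.

Let $\PP_b$ be the orthogonal projection in $L^2(\varrho\,dx)$ onto divergence-free fields. It is bounded on Sobolev spaces and depends smoothly on $b$. Its kernel consists of the fields $b\nabla\varphi$. Such a field $z$ equals $\G_b\dv z$, where
\[
\G_bf=\nabla\Delta^{-1}f-\PP_b\big((1-b)\nabla\Delta^{-1}f\big).
\]
Since $1-b$ has compact support, $\G_b$ maps $H^j$ into $\{z\in L^6:\nabla z\in H^j\}$.

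For a solution bounded in $H^4$, put $v=\PP_bu$ and $z=u-v$. The equation for $P$ gives
\begin{equation}\label{xi}
z=\e\partial_t\xi+O(\e)\quad\text{in }L^6\cap W^{1,\infty},\qquad \xi=-\G_bP .
\end{equation}
Writing $\varrho z=\nabla\varphi$ and using $D_t\varrho=0$, we find
\[
\varrho D_tu=\varrho(\partial_tv+v\cdot\nabla v+\cu v\times z)+\tfrac12|z|^2\nabla\varrho+\nabla\big(D_t\varphi-\tfrac12\varrho|z|^2\big).
\]
The left side is a gradient, so
\begin{equation}\label{slow}
\partial_tv=\PP_b\big(-v\cdot\nabla v-\cu v\times z+\tfrac12|z|^2\nabla\log b\big).
\end{equation}
The last term is the force exerted by the sound.

\subsection{A Carleman estimate}
The next lemma is of the type introduced by Burq \cite{Bu}. The proof follows the method of Datchev \cite{Dat}, and we include it because we need uniform constants.

\begin{lem}\label{carl}
Let $b\ge M^{-1}$, $\|b\|_{W^{2,\infty}}\le M$, and $b=1$ outside $B_{\rho_0}$, $\rho_0\ge1$. There are $C$ and $\rho_1>\rho_0$, depending only on $M$ and $\rho_0$, with the following property. For each $\tau>0$ there is a weight $\varpi$ with $(C+C/\tau)^{-C(1+\tau)}\le\varpi\le1$ such that, for $f\in H^2$,
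\[
\int\frac{\varpi^2|x||f|^2}{1+|x|^3}\le C(1+\tau^{-4})\int\varpi^2|(\LL_b-\tau^2)f|\Big(|\nabla f|+\big(1+\tau+|x|^{-1}\big)|f|\Big).
\]
If $\tau\ge1$, then $\varpi=1$ outside $B_{\rho_1}$ and $\varpi\le2e^{-\tau}$ on $B_{\rho_0}$.
\end{lem}

\begin{proof}
In this proof $r=|x|$ and $'=\partial_r$, and norms are taken in $L^2(S^2)$. Put $Q=b^{-1/2}\Delta b^{1/2}$, $L=K(1+\tau)$, $\rho=\sqrt2L\rho_0/\tau$, and
\[
\Phi=\big(L^2\min\{1,\rho_0^2/r^2\}-\tau^2/2\big)_+,\qquad
w=\begin{cases}r^2,&r\le\rho,\\ \rho^2(3-2\rho/r),&r\ge\rho.\end{cases}
\]
Then $0<w'\le2w/r$ and $w\le3\rho^2$. For large $K$,
\begin{equation}\label{wt}
\big(w(\Phi+\tau^2\varrho)\big)'-2w^2Q^2/w'\ge\tau^2w'/2 .
\end{equation}
Indeed, the term $2L^2r$ dominates for $r<\rho_0$, while $\varrho=1$ and $Q=0$ for $r>\rho_0$.

Let $\vartheta$ solve $\vartheta^2-\vartheta'=\Phi$ with $\vartheta=0$ for $r\ge\rho$. By comparison, $0\le\vartheta\le2L\rho_0/(\rho_0+r)$. Put $\varpi=\exp(-\int_r^\infty\vartheta)$. The stated bounds on $\varpi$ follow; for the last one, note that $(1/\varpi)''=\Phi/\varpi$ and $\Phi\ge\tau^2$ on $[\rho_0,\rho_0+1]$.

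With $g=r\varpi b^{-1/2}(\tau^2-\LL_b)f$, the function $X=r\varpi b^{1/2}f$ satisfies
\[
X''+r^{-2}\Delta_{S^2}X+(\Phi+\tau^2\varrho)X=2\vartheta X'+QX+g .
\]
Put $\mathscr E=\|X'\|^2-r^{-2}\|\nabla_{S^2}X\|^2+\langle(\Phi+\tau^2\varrho)X,X\rangle$. In $(w\mathscr E)'$, the angular term and the term containing $\vartheta$ are nonnegative. The Cauchy--Schwarz inequality and \eqref{wt} give
\[
(w\mathscr E)'\ge\tfrac12\tau^2w'\|X\|^2-2w|\langle g,X'\rangle| .
\]
Integrate over $r>0$ for compactly supported $f$, and conclude by density.
\end{proof}

\subsection{The trapped mode}
Let $b^0=1/\varrho^0=e^{S^\kappa/\gamma}$, $\V=b^0/r^2$ and $\V_0=\V(y_*)$. Take $\kappa_0$ so small that $S^\kappa$ has a stable circular ray at $y_*$ for $0\le\kappa\le\kappa_0$. Choose $\rho_0$ so that $B_{\rho_0-1}$ contains the supports of $S_*$ and $h-1$, and put $B=B_{\rho_0}$, $B'=B_{\rho_1+2}$.

On functions $f(y)\cos n\theta$, the operator $\LL_{b^0}$ acts as $-r^{-1}\nabla_y\cdot(rb^0\nabla_y)+n^2\V$. In the variable $n^{1/2}(y-y_*)$, the operator $(\LL_{b^0}-n^2\V_0)/n$ tends to a harmonic oscillator $\mathsf H$. Its eigenvalues are $(2j_1+1)\nu_1+(2j_2+1)\nu_2$ with $j_1,j_2\ge0$, where the $\nu_i^2$ are the eigenvalues of $\frac12b^0\V''$ at $y_*$. The hypothesis on the Hessian says exactly that
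\begin{equation}\label{nr}
2(\nu_1+\nu_2)\notin\operatorname{spec}\mathsf H .
\end{equation}

Fix a Gevrey function $\V_1(y)\ge0$ that vanishes near $y_*$, is constant outside a compact set, and satisfies $\V+\V_1\ge\V_0+ch$. Let $\mathscr C_m$ be the space of functions that are even in $\theta$ and change sign under $\theta\mapsto\theta+\pi/m$. Their angular frequencies are $m,3m,\dots$.

By the harmonic approximation \cite[Chapter 4]{DS}, for large $m$ the lowest eigenvalue $E$ of $\LL_{b^0}+m^2\V_1$ on $\mathscr C_m$ is simple, with a gap at least $cm$. Its normalized eigenfunction $\phi$ has angular frequency $m$ and tends, after rescaling, to the ground state of $\mathsf H$. Moreover
\begin{equation}\label{gs}
E=m^2\V_0+m(\nu_1+\nu_2)+o(m),\qquad \int h|\nabla\phi|^2+m^2\int\V_1\phi^2\le Cm,
\end{equation}
and $\|\phi\|_j\le C_jm^j$ by elliptic regularity.

Now let $\beta$ be $G_{2m}$-invariant with $\|\beta-b^0\|_j\le m^{-C_j}$. On the circle $|\lambda-E|=1$, the resolvent of $\LL_{b^0}+m^2\V_1$ on $\mathscr C_m$ gains two derivatives, with norm $\preceq1$. Hence the ground state $\phi[\beta]$ of $\LL_\beta+m^2\V_1$ on $\mathscr C_m$ depends analytically on $\beta$, and its first two derivatives in $\beta$ are $\preceq1$.

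On $\mathscr C_m$ we have $\int\beta|\nabla f|^2\ge(1-o(1))m^2\int\V f^2$, and $\mathscr C_m$ is stable under multiplication by functions of $y$. Agmon's weighted energy identity therefore shows that $\phi[\beta]$ is exponentially small away from $y_*$. Fix a Gevrey cutoff $\chi(y)$, equal to $1$ near $y_*$ and supported in $B\cap\{r>0,\ \V_1=0\}$. Define
\begin{equation}\label{qm}
\zeta=\frac{\chi\phi[\beta]}{\|\chi\phi[\beta]\|},\qquad \omega^2=\int\beta|\nabla\zeta|^2;\qquad\text{then}\quad \|\LL_\beta\zeta-\omega^2\zeta\|_j\le e^{-cm}.
\end{equation}
For $\beta=b^0$ we write $\zeta_0$ and $\omega_0$. Then $\omega_0^2=E+O(e^{-cm})$.

\subsection{Non-resonance and local smoothing}
We move the trapped mode out of the way by setting
\[
\LL^\sharp=\LL_{b^0}+3\langle\cdot,\zeta_0\rangle\zeta_0 .
\]
It is known that trapping has only a polynomial effect on the resolvent at most frequencies \cite{LSW}. We need such a bound at the particular frequencies $\omega_0$ and $2\omega_0$.

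\begin{lem}\label{gap}
There is $n_0$ such that the following holds for almost every $\kappa\in(0,\kappa_0)$ and all large $m\in n_0\mathbb N$. The Dirichlet realization of $\LL^\sharp$ in $B'$, acting on $G_{n_0}$-invariant functions, has no eigenvalue within $m^{-5}$ of $E$ or of $4E$.
\end{lem}

\begin{proof}
We have $\partial_\kappa b^0=(h-1)b^0$. So \eqref{gs} gives $\partial_\kappa\log E\le-1+C_0/m$.

Let $f$ be a normalized Dirichlet eigenfunction with a single angular frequency $n\in n_0\mathbb Z$, $n\ge0$, and with eigenvalue $\lambda$. Assume that $|\lambda-k^2E|\le1$ for some $k\in\{1,2\}$. By \eqref{qm}, $\langle f,\zeta_0\rangle=O(e^{-cm})$. We claim that, for large $m$,
\begin{equation}\label{nonc}
\int hb^0|\nabla f|^2\ge(C_0+2)\lambda/m .
\end{equation}

Suppose that this fails along a sequence, on which we may assume that $\kappa$ converges. Then $\int h|\nabla f|^2\le Cm$. Testing the equation with $hf$ gives $\int hf^2\le C/m$. Let $\mathbf X=\chi(y)(y-y_*)$. Testing with $\mathbf X\cdot\nabla f+\frac12(\dv\mathbf X)f$ gives
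\[
\int 2b^0\,\partial_{y_i}\mathbf X_j\,\partial_{y_i}f\,\partial_{y_j}f-(\mathbf X\cdot\nabla b^0)|\nabla_yf|^2-(\mathbf X\cdot\nabla\V)|\partial_\theta f|^2=O(1).
\]
Here $\partial_{y_i}\mathbf X_j=\delta_{ij}+O(h)$, $|\mathbf X\cdot\nabla b^0|\le b^0+Ch$ and $|\mathbf X\cdot\nabla\V|\le Ch$. Hence $\int|\nabla_yf|^2\le Cm$, and
\[
\lambda=\int b^0|\nabla_yf|^2+\V|\partial_\theta f|^2+o(1)=n^2\V_0+O(m).
\]
Thus $|n-km|\le C$, with $C$ independent of $n_0$. Choosing $n_0>C$ forces $n=km$.

The bounds on $\int hf^2$ and $\int|\nabla_yf|^2$ make the rescaled functions compact in $L^2$. A limit is an eigenfunction of $\mathsf H$ with eigenvalue $k(\nu_1+\nu_2)$. For $k=1$ it is the ground state, which contradicts $\langle f,\zeta_0\rangle\to0$. For $k=2$ it contradicts \eqref{nr}. This proves \eqref{nonc}.

The ordered eigenvalues are continuous and piecewise analytic in $\kappa$. Whenever $|\lambda-k^2E|\le1$, the Hellmann--Feynman formula and \eqref{nonc} give $\partial_\kappa\log(\lambda/E)\ge1/m$. So each eigenvalue lies within $m^{-5}$ of $k^2E$ only on a $\kappa$-interval of length $O(m^{-6})$. By Weyl's law only $O(m^3)$ eigenvalues are involved. The exceptional set has measure $O(m^{-3})$, and the Borel--Cantelli lemma applies.
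\end{proof}

We fix such a $\kappa$ and take $m\in n_0\mathbb N$ large. All functions below are $G_{n_0}$-invariant.

\begin{lem}\label{smooth}
Let $|k|\in\{1,2\}$. Let $f\in L^2(\R;H^2)$ have spectrum, with respect to $-i\e\partial_t$, in $|\tau-k\omega_0|\le m^{-7}$. If $(\e^2\partial_t^2+\LL^\sharp)f=G'+G''$ with $G'$ supported in $\R\times B'$, then
\[
\|f\|_{L^2(\R\times B')}\preceq\|G'\|_{L^2L^2}+\e^{-1/2}\|G''\|_{L^1L^2}.
\]
\end{lem}

\begin{proof}
Let $J=\{\lambda:|\lambda-k^2\omega_0^2|\le m^{-5}/2\}$ and $R(\lambda)=(\LL^\sharp-\lambda)^{-1}$. We first show that
\begin{equation}\label{res}
\|1_{B'}R(\lambda+i\sigma)1_{B'}\|\preceq1,\qquad \lambda\in J,\quad 0<|\sigma|\le1 .
\end{equation}
Let $g$ be supported in $B'$ and $w=R(\lambda+i\sigma)g$. Let $Y$ and $Y_e$ be the $L^2$ norms of $w$ on $B_{\rho_1+3}$ and on $B_{\rho_1+3}\setminus B_{\rho_1}$. The imaginary part of the energy identity and elliptic regularity give
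\[
|\sigma|\|w\|^2\le\|g\|Y,\qquad \|w\|_1\preceq\|w\|+\|g\|,\qquad \|w\|_{H^1(B')}\preceq Y+\|g\| .
\]
Apply Lemma \ref{carl} with $\tau^2=\lambda$ and source $g+i\sigma w-3\langle w,\zeta_0\rangle\zeta_0$. The last term is supported where $\varpi\le2e^{-\tau}$. Using Hardy's inequality, we get
\[
Y_e^2\preceq\|g\|Y+\|g\|^2+e^{-\tau}Y^2 .
\]
Lemma \ref{gap}, applied to $w$ times a radial cutoff in $C_c^\infty(B')$ that equals $1$ on $B_{\rho_1+1}$, gives $Y\preceq\|g\|+Y_e$. Hence $Y\preceq\|g\|$, which is \eqref{res}.

It follows that $\|1_{B'}R(\lambda+i\sigma)\|^2\preceq|\sigma|^{-1}$. Let $J'$ be the middle half of $J$. Kato's smoothing theorem \cite[Theorems XIII.25 and XIII.30]{RS} turns \eqref{res} into
\begin{equation}\label{kato}
\int_{J'}\|1_{B'}R(\lambda+i\sigma)g\|^2d\lambda\preceq\|g\|^2,\qquad g\in L^2,
\end{equation}
uniformly in $\sigma$. (The spectral part of $g$ outside $J$ is estimated directly.)

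Take the Fourier transform in the time $t/\e$. Then $1_{B'}\hat f(\tau)$ is the limit, as $\sigma\downarrow0$, of $1_{B'}R(\tau^2+i\sigma)(\hat G'+\hat G'')$, and $\tau^2\in J'$ on the support of $\hat f$. Estimate the first term by \eqref{res} and Plancherel's theorem, and the second by \eqref{kato} and Minkowski's inequality. Returning to the time $t$ gives the result.
\end{proof}

\section{Uniform estimates}

Let $m$ be the least multiple of $n_0$ above $K|\log\e|$. The constant $K\ge1$ is chosen so that $e^{-cm}\le\e^{12}$ in \eqref{qm}. Let $\mathscr D$ be the set of functions $\eta(\LL_{b^0})g$, where $\eta\in C_c^\infty(0,\infty)$ and $g\in C_c^\infty$ is $G_{n_0}$-invariant. Put
\[
\psi=\cu(-\chi x_3e_\theta/r),\qquad \Psi=\varrho^0\psi .
\]
Then $\psi=e_r/r$ near the ray. Theorem \ref{main} will follow from the next result.

\begin{thm}\label{persist}
There is $s_0$ with the following property. Let $f\in\mathscr D$, let $\e$ be small, and let $\e^{1/10}\le A\le m^{-s_0}$. The solution with data $b=b^0$, $q=\sqrt\gamma(f+A\zeta_0)$, $u=0$ exists on $[0,1]$. For fixed $T\in(0,1]$,
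\[
\Ea\ge c\sqrt T\,A,\qquad \Ew=\Big(\frac{T^2}{4r_*^2}+o(1)\Big)A^2\qquad\text{as }\e\to0 .
\]
\end{thm}

The rest of this section proves this theorem. The solution is $G_{n_0}$-invariant by uniqueness. We put
\[
W=(W_P,W_u)=e^{-t\A_{b^0}/\e}(f,0),\qquad d(t)=(1+t/\e)^{-1},
\]
and note that $\int_0^1d\,dt\preceq\e$.

\subsection{Estimates of high order}
We follow the scheme of \cite{MS01}, which estimates time derivatives and vorticity and then uses ellipticity. We use weighted norms similar to those of \cite{JKL}. Let $\Lambda_0\ge m$ and $\Lambda\ge m^3$ be fixed powers of $m$, and for $m-1\le k\le3m$ put
\[
|g|_k=\sum_{j+|\alpha|\le k}\frac{\|(\e\partial_t)^j\partial_x^\alpha g\|}{j!\,\alpha!\,\Lambda_0^j\Lambda^{|\alpha|}} .
\]
Let $|g|_{k,\infty}$ be the same sum with $L^\infty$ norms, and $|g|_k^0$ the sum of the terms with $\alpha=0$. The following rules hold, as do their versions without time derivatives.

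\begin{itemize}
\item[(a)] $|g_1g_2|_k\le|g_1|_{k,\infty}|g_2|_k$. The fixed Gevrey coefficients have $|g|_{k,\infty}\le C$.
\item[(b)] $|g_1g_2|_k\preceq|g_1|_k|g_2|_k$. The commutators $[(\e\partial_t)^j\partial^\alpha,g_1]\nabla g_2$, summed with the same weights, are $\preceq\min\{|g_1|_k,|g_1|_{k,\infty}\}|g_2|_k$.
\item[(c)] $|\nabla g|_{k-1}\le Cm\Lambda|g|_k$, $\ |\e\partial_tg|_{k-1}\le Cm\Lambda_0|g|_k$, and $|g|_k\le|g|_k^0+C\Lambda^{-1}|\nabla g|_{k-1}$.
\item[(d)] If $|b-b^0|_k\le A^{1/2}$, then $|\varrho-\varrho^0|_k\le C|b-b^0|_k$, and for vector fields
\[
|w|_k\le C|w|_k^0+C\Lambda^{-1}\big(|\dv w|_{k-1}+|\cu(\varrho w)|_{k-1}\big).
\]
\end{itemize}
Rules (a)--(c) follow from Leibniz's formula; in (b), apply Sobolev's inequality to the factor with fewer derivatives. For (d), use a Neumann series, the identity $\cu w=b\cu(\varrho w)+\varrho\nabla b\times w$, and (c).

\begin{lem}\label{old}
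Let $\chi_1$ be a Gevrey cutoff equal to $1$ on $B$. If $\Lambda$ is a large enough power of $m$, then
\[
|W|_{m+1}\le C,\qquad |W|_{m+1,\infty}\le Cd,\qquad |\chi_1W|_{m+1}\le Cd^3 .
\]
\end{lem}

\begin{proof}
We have $W_u=b^0\nabla\varphi$. In the time $t/\e$, the functions $W_P$ and $\varphi$ solve the wave equation for $\LL_{b^0}$ with data $(f,0)$ and $(0,-f)$. The boundary values of the cutoff resolvent of $\LL_{b^0}$ are analytic on $(0,\infty)$ \cite[Chapter 4]{DZ}. Integration by parts in the spectral theorem then gives local decay faster than any power of $d$.

By finite speed of propagation, $f$ is a Schwartz function. Treating $\dv((b^0-1)\nabla\,\cdot)$ as a source in the free wave equation, we obtain $\|W\|_{L^\infty}\le Cd$. These bounds involve finitely many derivatives of $\eta$. So they hold for $(\e\partial_t)^jW$ with constants $C^{1+j}$.

With $(\Lambda_0,\Lambda)=(m,m^3)$, rules (c), (d) and the equation give $|W|_{3m}\le C$. Interpolate between this bound and the decay estimates, by splitting in frequency and using Bernstein's inequality. Since $d\ge e^{-m}/2$, each spatial derivative up to order $m+1$ costs only a factor $m^C$. Enlarging $\Lambda$ proves the lemma.
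\end{proof}

\begin{lem}\label{high}
The solution exists on $[0,1]$, and $b=1$ outside $B$. For suitable $\Lambda_0,\Lambda$,
\[
|U-W|_m\preceq A,\qquad |b-b^0|_m\preceq\e+tA .
\]
\end{lem}

\begin{proof}
Put $\hat U=(\hat P,\hat u)=U-W$ and $\hat b=b-b^0$. Let $\Lambda_1$ be a value of $\Lambda$ allowed in Lemma \ref{old}, and take $\Lambda_0=m^2\Lambda_1$, $\Lambda=m^4\Lambda_1$.

At $t=0$ we work with the scales $(\Lambda_0,\Lambda_1)$. Rules (c) and (d), applied to $\phi$ and $b^0\nabla\phi$, bound the spatial norm of $\zeta_0$ by $C$. By (b), the spatial norm of $\hat P(0)=A\zeta_0+O(\e)$ is at most $CA$. Let $a_j$ and $a_j'$ be the parts of $|\hat U(0)|_m$ and $|\hat b(0)|_m$ with at most $j$ time derivatives. While these are at most $1$, the equations give
\[
a_{j+1}'\preceq\e,\qquad a_{j+1}\le a_0+Cm\Lambda_1\Lambda_0^{-1}a_j+m^C(a_j'+\e).
\]
By induction, $|\hat U(0)|_m\le CA$ and $|\hat b(0)|_m\preceq\e$. These bounds persist for the larger scale $\Lambda$.

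Now suppose that $|\hat U|_m+|\hat b|_m\le A^{1/2}$ on an interval, and let $\mathscr N$ be the supremum of $|\hat U|_m$ there. Particles move by $o(1)$, so $b=1$ outside $B$. The equation $D_t\hat b=-u\cdot\nabla b^0$ gives $|\hat b|_m\preceq\e+t\mathscr N$. Hence $|\hat b\,W|_m+|\hat b\nabla W|_m\preceq\e d^2$. Next,
\[
D_t\hat U+\e^{-1}\big((1+(\gamma-1)\e P)\dv\hat u,\ b\nabla\hat P\big)=N(U,W)-\e^{-1}(0,\hat b\nabla W_P),
\]
and the right side has $|\cdot|_m\preceq d$.

Apply $(\e\partial_t)^j$ and use the symmetrizer $\operatorname{diag}((1+(\gamma-1)\e P)^{-1},\varrho)$. The singular terms cancel. The commutator with $\e^{-1}b$ is not singular, because $\partial_tb=-u\cdot\nabla b$. By (b), $|\hat U|_m^0\preceq A+\mathscr N^2$.

The vorticity $\Omega=\cu(\varrho u)$ satisfies $D_t\Omega=[u\cdot\nabla,\cu](\varrho u)$, so $|\Omega|_{m-1}\preceq A+\mathscr N^2$. Up to terms with $|\cdot|_{m-1}\preceq\e$,
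\[
\nabla\hat P=-\varrho\,\e\partial_t\hat u,\qquad \dv\hat u=-\e\partial_t\hat P,\qquad \cu(\varrho\hat u)=\Omega .
\]
Since $m\Lambda_0/\Lambda=1/m$, rules (c) and (d) give $\mathscr N\preceq A+\mathscr N^2\preceq A$. This improves the assumption, and the continuation principle finishes the proof.
\end{proof}

\subsection{Decomposition of the solution}
For a scalar or a vector field $g$, let $g^\circ$ be $g$ minus its average over the rotations by multiples of $\pi/m$. Put $\beta=b-b^\circ$. Let $\zeta(t)$ and $\omega(t)$ be given by \eqref{qm}, and put $\Theta(t)=\int_0^t\omega$.

Say that $g$ is \emph{slow of size $\sigma$} if $\sup_t\|g\|_j+\int\|\partial_tg\|_jdt\preceq\sigma$ for each fixed $j$. Since $\partial_tb=O_*(A+d)$, the differences $b-b^0$, $\zeta-\zeta_0$ and $\omega-\omega_0$ are slow of size $A$. Also $|\dot\omega|\preceq1$.

Set $\tilde W=(W_P,b\varrho^0W_u)$ and $U'=(P',u')=U-\tilde W=O_*(A)$. Then $v=\PP_bu'$, and we put $z'=u'-v$. Lemmas \ref{old} and \ref{high} give
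\begin{equation}\label{up}
\partial_tU'+\e^{-1}\A_bU'=N(U',U')+O_*(d).
\end{equation}
As in \eqref{xi} and \eqref{slow}, we obtain
\begin{gather}
z'=\e\partial_t\xi+\e\,O(A^2+d),\qquad \xi=-\G_bP',\label{xi2}\\
\partial_tv=\PP_b\mathcal J,\qquad \mathcal J=-v\cdot\nabla v-\cu v\times z'+\tfrac12|z'|^2\nabla\log b+O_*(d).\label{v2}
\end{gather}
The error in \eqref{xi2} is measured in $L^6$, and its gradient in $H^j$, up to powers of $m$. By \eqref{v2}, $v$ is slow of size $A^2$.

The vectors
\[
e_1=(\zeta,0),\qquad e_2=(0,b\nabla\zeta/\omega)
\]
are orthonormal for $\langle\cdot,\cdot\rangle_b$, because $\int b^\circ|\nabla\zeta|^2=0$. They are orthogonal to $V=(0,v)$. We decompose orthogonally
\[
U'=V+p_1e_1+p_2e_2+Z,\qquad Z=(Z_P,Z_u).
\]
By \eqref{qm}, $\A_be_1=\omega e_2$ and $\A_be_2=-\omega e_1+\e D$, where
\begin{equation}\label{D}
D=\big((\e\omega)^{-1}\dv(b^\circ\nabla\zeta),0\big)+O_*(\e^{10}).
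\end{equation}
The vector $D$ is supported in $B$, has zero velocity component, and is orthogonal to $e_1$.

Apply rules (c) and (d), without time derivatives, to $v$, $\phi[\beta]$ and $\beta\nabla\phi[\beta]$; here we replace $\Lambda$ by $m\Lambda$ to allow for the rotations. With Lemma \ref{high}, this shows that $g=Z,\ b^\circ,\ v^\circ$ satisfy $\|g\|_{m-1}\le m^{Cm}$. Since $m\ge|\log\e|$, interpolation gives
\begin{equation}\label{equiv}
\|g\|_j\preceq\|g\|+\e^{10},\qquad g=Z,\ b^\circ,\ v^\circ .
\end{equation}

We now assume that on an interval $[0,T_1]\subset[0,1]$
\begin{equation}\label{boot}
\|Z\|\le\e^{1/2}A^{1/2},\qquad \|b^\circ\|+\|v^\circ\|\le\e A^{-1/4},
\end{equation}
and we shall improve both bounds. They hold strictly at $t=0$, where $Z=O_*(\e)$ and $b^\circ=0$, $v^\circ=0$.

\begin{lem}\label{form}
Under \eqref{boot}, we have $p_1+ip_2=a(t)e^{-i\Theta/\e}$ with $|a-A|+\int|\dot a|\,dt\preceq A^2$. Moreover
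\begin{equation}\label{Z}
\partial_tZ+\e^{-1}\A_bZ=\sum_{|k|\le2}e^{ik\Theta/\e}F_k+F'-\partial_tV-\lambda_1e_1-\lambda_2e_2 .
\end{equation}
Here $|\lambda_i|\preceq A^2+d$ and $\int\|F'\|_jdt\preceq\e^{1/2}A^{3/2}$. The $F_k$ are slow of size $A^{3/4}$. They are supported in $B$, except for the summand $N(V,V)$ of $F_0$.
\end{lem}

\begin{proof}
Put $\lambda_1=\dot p_1-\omega p_2/\e$ and $\lambda_2=\dot p_2+\omega p_1/\e$. Pair \eqref{up} with $e_1$ and $e_2$, and use the skew-adjointness of $\A_b$. This gives $|\lambda_i|\preceq A^2+d+|\langle Z,D\rangle_b|$. The last term is $\preceq\e^{1/2}A^{1/4}\le A^2$. Since $a(0)=A+O(m^C\e)$, the first assertion follows.

Equation \eqref{Z} holds with its first two terms on the right replaced by
\[
N(U',U')-p_1\partial_te_1-p_2\partial_te_2-p_2D+O_*(d).
\]
We check that each of these terms has the stated form. In $N(U',U')$, the terms containing $Z$ go into $F'$. The others are of degree at most two in $(p_1,p_2)$, with slow coefficients. Next,
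\[
\partial_tb=-v\cdot\nabla b-p_2\,\omega^{-1}b\nabla\zeta\cdot\nabla b+O_*(\e^{1/2}A^{1/2}+d),
\]
and $\partial_te_i$ is a linear function of $\partial_tb$ with slow coefficients. So $p_i\partial_te_i$ has the stated form too.

For the singular term $p_2D$, introduce $b^\flat=b^\circ+\e(\xi\cdot\nabla b)^\circ$. By \eqref{xi2},
\begin{equation}\label{flat}
\partial_tb^\flat=-(v\cdot\nabla b)^\circ+O_*(\e A^2+d),\qquad \|(v\cdot\nabla b)^\circ\|_j\preceq\|v^\circ\|_j+A^2\|b^\circ\|_{j+1}.
\end{equation}
Hence $b^\flat/\e$ is slow of size $A^{-1/4}$. Since $\xi=-p_1\G_b\zeta-\G_bZ_P$,
\[
b^\circ/\e=b^\flat/\e+p_1(\G_b\zeta\cdot\nabla b)^\circ+O_*(\e^{1/2}A^{1/2}).
\]
Inserting this in \eqref{D} completes the proof.
\end{proof}

\subsection{Averages of the remainder}
The next lemma gains a factor $\e^{1/2}$ over \eqref{boot}.

\begin{lem}\label{avg}
Under \eqref{boot}, for $t_1\le T_1$ and $|k|\in\{1,2\}$,
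\[
\Big\|\int_0^{t_1}Z\,dt\Big\|_{L^6}\preceq\e A,\qquad
\Big\|\int_0^{t_1}Ze^{-ik\Theta/\e}dt\Big\|_{L^2(B)}\preceq\e A^{1/2}.
\]
\end{lem}

\begin{proof}
We have $Z=(P',z')-p_1e_1-p_2e_2$. The integral of $z'$ is controlled by \eqref{xi2}. That of $P'$ is controlled by Sobolev's inequality and $\nabla P'=-\e\partial_t(\varrho u')+\e O_*(A^2+d)$. For $p_ie_i$, integrate by parts in time. This proves the first bound.

For the second, let $I=[0,t_1]$. Extend $Z$ by zero outside $I$, and extend $b$ and $\zeta$ by their values at the endpoints. Let
\[
\Pi=\eta_0\big(m^7(-i\e\partial_t-k\omega_0)\big),
\]
where $\eta_0\in C_c^\infty(-1,1)$ is real and equals $1$ near $0$. Then $\Pi$ is a convolution in time whose kernel, in the variable $t/\e$, has all moments $\preceq1$. This has the following consequences.
\begin{itemize}
\item $\Pi$ and $\e\partial_t\Pi$ have norm $\preceq1$ on $L^2_t$ and from measures to $L^1_t$. From measures to $L^2_t$, their norm is $\preceq\e^{-1/2}$.
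\item $[\Pi,g]$ has norm $\preceq\e\sup|\partial_tg|$ on $L^2_t$.
\item If $g$ is slow of size $\sigma$, then $\int\|\Pi(1_Ig)\|_jdt\preceq\e\sigma$, because $k\omega_0$ is far from $0$.
\end{itemize}

On the whole time axis, \eqref{Z} reads
\[
\e\partial_tZ+\A_bZ=\e\big(\mu'+\mu''+1_IN(V,V)-1_I\partial_tV\big).
\]
Here $\mu'=O_*(A^{3/4})$ is supported in $I\times B$. The term $\mu''$ is a measure in time of total mass $O_*(\e^{1/2}A^{1/2})$. It contains $F'$, the $O(d)$ parts of the $\lambda_i$, and the two jumps of $Z$.

Put $Y=(Y_P,Y_u)=\Pi Z$. Apply $\Pi$ to the equation. Then apply $\e\partial_t$ to its first component and subtract the divergence of the second. The term $\partial_tV$ drops out, and we obtain
\begin{equation}\label{Y}
(\e^2\partial_t^2+\LL_b)Y_P=G'+G'' .
\end{equation}
The term $G'$ comes from $\mu'$ and from $[\Pi,b]\nabla Z_P$, and is supported in $\R\times B$. The properties of $\Pi$ give
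\[
\|G'\|_{L^2L^2}+\|G''\|_{L^2L^2}+\e^{-1/2}\|G''\|_{L^1L^2}\preceq\e A^{1/2}.
\]

Now $\LL^\sharp Y_P-\LL_bY_P=\dv((b-b^0)\nabla Y_P)+3\langle Y_P,\zeta_0\rangle\zeta_0$. Since $\langle Z_P,\zeta\rangle=0$, the quantity $\langle Y_P,\zeta\rangle$ is a commutator, with $L^2_t$ norm $\preceq\e A^{1/2}$. Also $b-b^0$ and $\zeta-\zeta_0$ are $O_*(A)$ and supported in $B$. Lemma \ref{smooth} therefore yields
\[
\|Y_P\|_{L^2(\R\times B')}\preceq\e A^{1/2}+A\|Y_P\|_{L^2H^2(B)} .
\]
Interior elliptic regularity in \eqref{Y} gives
\[
\|Y_P\|_{L^2H^2(B)}\preceq\|Y_P\|_{L^2(\R\times B')}+\e A^{1/2}.
\]
As $A\le m^{-s_0}$, both norms are $\preceq\e A^{1/2}$. The second component of the filtered equation then bounds $\e\partial_tY_u$, and hence $Y_u$, in $L^2(\R\times B)$ by the same quantity.

Finally let $g=1_Ie^{ik\Theta/\e}$. If $t$ and $t+\e\sigma$ lie in $I$, then
\[
g(t+\e\sigma)=g(t)e^{ik\omega(t)\sigma}+O(\e\sigma^2\sup|\dot\omega|).
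\]
The symbol of $\Pi$ equals $1$ at $k\omega(t)$, because $|\omega-\omega_0|\preceq A$. The set of $t$ for which exactly one of the two points lies in $I$ has measure at most $2\e|\sigma|$. Hence $\|g-\Pi g\|_{L^1}\preceq\e$. The lemma now follows from
\[
\int Z\bar g\,dt=\int Y\bar g\,dt+\int Z\,\overline{(g-\Pi g)}\,dt. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{persist}]
We first improve \eqref{boot}. Pair \eqref{Z} with $Z$ in $\langle\cdot,\cdot\rangle_b$. The terms $\A_bZ$, $\partial_tV$ and $\lambda_ie_i$ contribute nothing. In the terms containing $F_k$ we integrate by parts in time and use Lemma \ref{avg}; note that $F_0$ is slow in $L^{6/5}$. The terms containing $F'$ and $\partial_t\varrho$ are estimated directly. We obtain
\[
\|Z\|^2\preceq\e^2+A^{3/4}\cdot\e A^{1/2}+\e A^2\preceq\e A^{5/4}.
\]

Next, $\PP_\beta$ commutes with the rotations by $\pi/m$, and $\PP_b-\PP_\beta$ has norm $\preceq\e A^{-1/4}$ on $L^2$. By \eqref{v2} and an integration by parts in time,
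\[
\|v^\circ(t)\|\preceq\e+\sup_{t'\le t}\Big\|\int_0^{t'}\mathcal J^\circ dt\Big\| .
\]
We have $(v\cdot\nabla v)^\circ=O_*(\e A^{7/4})$. By \eqref{xi2}, the time integral of $\cu v\times z'$ is $O_*(\e)$. Finally
\begin{equation}\label{zz}
|z'|^2=p_2^2\,|\beta\nabla\zeta/\omega|^2+2p_2\,Z_u\cdot\beta\nabla\zeta/\omega+O_*(\e A).
\end{equation}
The first term is $G_{2m}$-invariant, so it contributes to $\mathcal J^\circ$ only through $b^\circ$, by $O_*(\e A^{7/4})$. By Lemma \ref{avg} with $|k|=1$, the second contributes $\preceq\e A^{3/2}$ to the time integral. Thus $\|v^\circ\|\preceq\e$. Then \eqref{flat} gives $\|b^\circ\|\preceq\e$.

For large $s_0$ these bounds improve \eqref{boot}. By continuity, \eqref{boot} and Lemma \ref{form} hold on $[0,1]$.

The vectors $e_i$ are supported in $B$, so $\|(P',z')\|_{L^2(B)}\ge c|a|\ge cA/2$. The norm of $\tilde W$ in $L^2((0,1)\times B)$ is $\preceq\e^{1/2}$. This proves the bound on $\Ea$.

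For $\Ew$, test \eqref{v2} with $\varrho\psi$, and use \eqref{zz}. This gives
\[
\frac{d}{dt}\int v\cdot\Psi=\frac{p_2^2}{2}\int\frac{b^0|\nabla\zeta_0|^2}{\omega_0^2}\,\psi\cdot\nabla\log b^0+o(A^2)+O(m^Cd).
\]
By \eqref{gs}, the probability density $b^0|\nabla\zeta_0|^2/\omega_0^2$ concentrates on the ray. There $\partial_r\V=0$, so $\psi\cdot\nabla\log b^0=2/r_*^2$. Also $\int_0^tp_2^2\,dt=\frac12A^2(t+o(1))$. Hence
\[
\int v(t)\cdot\Psi=\frac{A^2}{2r_*^2}\,(t+o(1)).
\]
By \eqref{xi2} and Lemma \ref{old}, the time integral of $\int(u-v)\cdot\Psi$ is $\preceq\e$. Since $\bar v=0$, integrating over $[0,T]$ finishes the proof.
\end{proof}

\section{The rate of the incompressible limit}

\begin{proof}[Proof of Theorem \ref{main}]
Recall that $\|\zeta_0\|_j\le C_jm^j$ and $m\asymp|\log\e|$. Part (ii) is Theorem \ref{persist} with $f=0$ and $A=cm^{-s}$.

For (i), let $\mathcal O_j$ be the set of $q_0\in X^s$ such that $\Ea>j\mu$ and $\Ew>j\mu^2$ for some $\e<1/j$. For fixed $\e$ the solution depends continuously on the data, so $\mathcal O_j$ is open.

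We show that $\mathcal O_j$ is dense. The operator $\LL_{b^0}$ has trivial kernel, and the domains of its powers are Sobolev spaces. So the functions $\sqrt\gamma f$, $f\in\mathscr D$, that lie in the open unit ball are dense in $X^s$. Fix such an $f$ and let $q_0=\sqrt\gamma(f+A\zeta_0)$.
\begin{itemize}
\item If $s<\infty$, take $A=\delta m^{-s}$ with $\delta$ small and fixed. Then $q_0$ is within $C\delta$ of $\sqrt\gamma f$ in $H^s$.
\item If $s=\infty$, take $A=\max\{\mu^{1/2},\e^{1/10}\}$. Then $q_0\to\sqrt\gamma f$ in every Sobolev space.
\end{itemize}
In both cases $A/\mu\to\infty$, and Theorem \ref{persist} gives $q_0\in\mathcal O_j$ for small $\e$. By Baire's theorem, $\bigcap_j\mathcal O_j$ is a dense $G_\delta$. The last assertion of (i) is the case $s=\infty$, $\mu=\exp(-|\log\e|^{1/2})$.
\end{proof}

For the upper bound we need one more consequence of Lemma \ref{carl}. Under the hypotheses of Theorem \ref{upper}, the coefficient $b(t)$ satisfies those of that lemma uniformly in $t$. We enlarge $B$ so that it is centered at the origin and contains the support of $b(t)-1$.

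\begin{lem}\label{cluster}
There are $C,\sigma>0$ with the following property. If $0<\delta\le1$ and $g$ lies in the spectral subspace of $i\A_b$ for $[\tau-\delta,\tau+\delta]\setminus\{0\}$, then
\[
\|g\|_{L^2(B)}\le Ce^{C|\tau|}\delta^\sigma\|g\| .
\]
\end{lem}

\begin{proof}
Let $g=(P,z)$ with $\|g\|=1$. Since $z=\G_b\dv z$, we have $\|g\|_{L^6}\le C\|\A_bg\|\le C(|\tau|+\delta)$. So we may assume that $|\tau|\ge\delta^\sigma$.

We have $\|(\LL_b-\tau^2)P\|\le C(1+|\tau|)\delta$ and $\|P\|_2\le C(1+\tau^2)$. Lemma \ref{carl} gives $\int_B|x||P|^2\le C|\tau|^{-C}e^{C|\tau|}\delta$. By Hardy's inequality and interpolation,
\[
\|P\|_{H^1(B)}\le C|\tau|^{-C}e^{C|\tau|}\delta^{1/6}.
\]
Also $|\tau|\|z\|_{L^2(B)}\le C\|\nabla P\|_{L^2(B)}+C\delta$. Choose $\sigma$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Put $\ell=|\log\e|$. Divide $[0,T]$ into intervals of length comparable to $\e^{2/3}$. On an interval starting at $t_0$, put $\A=\A_{b(t_0)}$ and $g=(P,z)(t_0)$. Since $\partial_tb$ is bounded, Duhamel's formula gives
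\[
(P,z)(t)=e^{-(t-t_0)\A/\e}g+O(\e^{1/3})\quad\text{in }L^2 .
\]
The part of $g$ with spectrum in $|\tau|>c\ell$ has norm at most $(c\ell)^{-s}\|\A^sg\|\le C\ell^{-s}$.

Let $g_1$ be the remaining part, and put $\delta=\e^{1/3}$. Choose a Schwartz function $\eta$ with $|\eta|\ge1$ on a large fixed interval and with $\hat\eta$ supported in $[-1,1]$. By Plancherel's theorem, Lemma \ref{cluster} and the spectral theorem,
\begin{align*}
\delta\int|\eta(\delta t')|^2\|e^{-t'\A}g_1\|_{L^2(B)}^2dt'
&=\frac C\delta\int\Big\|\hat\eta\Big(\frac{\tau-i\A}{\delta}\Big)g_1\Big\|_{L^2(B)}^2d\tau\\
&\le Ce^{Cc\ell}\delta^{2\sigma}.
\end{align*}
For small $c$ this is a positive power of $\e$. Summing over the intervals gives $\Ea\le C\ell^{-s}$.

Now let $\varsigma=\varrho-\bar\varrho$ and $w=v-\bar v$, and put $\mathbf e=(\varsigma,w)$. By \eqref{slow},
\begin{equation}\label{diff}
\begin{aligned}
&\partial_t\varsigma+v\cdot\nabla\varsigma+w\cdot\nabla\bar\varrho=-z\cdot\nabla\varrho,\qquad \dv w=0,\\
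&\varrho(\partial_tw+v\cdot\nabla w+w\cdot\nabla\bar v)+\varsigma(\partial_t\bar v+\bar v\cdot\nabla\bar v)+\nabla\pi'\\
&\qquad=-\varrho\cu v\times z-\tfrac12|z|^2\nabla\varrho .
\end{aligned}
\end{equation}
By \eqref{xi}, the terms linear in $z$ contribute $O(\e)$ when tested against functions bounded in $W^{1,\infty}(0,T;L^2)$. The quadratic term is $O(\ell^{-2s})$ in $L^1_tL^1_x$. By $H^{3/4}\subset L^4$ and interpolation, it is $O(\ell^{3/2-2s})$ in $L^1_tL^2_x$. The energy estimate for \eqref{diff} gives $\sup_t\|\mathbf e\|\le C\ell^{3/2-2s}$. Since $s\ge4$, interpolation yields $\sup_t\|\mathbf e\|_1^2\le C\ell^{-2s}$.

Replace $(\varrho,v)$ by $(\bar\varrho,\bar v)$ on the left of \eqref{diff}. The resulting linear system consists of transport equations with a divergence constraint and with lower order coefficients in $L^\infty H^3$. Its adjoint can therefore be solved backward from any time $t$ in $H^3$, with time derivative in $H^2\subset L^\infty$. We take the final data $(0,\PP_{\bar b}(\bar b\Psi))$, where $\bar b=1/\bar\varrho$, so that the pairing at time $t$ is $\int w(t)\cdot\Psi$.

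The errors made in replacing the coefficients are $O(\|\mathbf e\|_1^2)$ in $L^1_x$, except for $\varsigma\,\partial_tw$. We integrate that term by parts in time and use the equation for $\varsigma$. This adds $O(\|\mathbf e\|_1^2+\|\mathbf e\|\|z\|_{L^2(B)})$. All these contributions are $O(\ell^{-2s})$ after integration in time. Hence $|\int w(t)\cdot\Psi|\le C\ell^{-2s}$, and \eqref{xi} gives $\Ew\le C\ell^{-2s}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A05} T. Alazard, Incompressible limit of the nonisentropic Euler equations with the solid wall boundary conditions, Adv. Differential Equations 10 (2005), 19--44.
\bibitem{A06} T. Alazard, Low Mach number limit of the full Navier--Stokes equations, Arch. Ration. Mech. Anal. 180 (2006), 1--73.
\bibitem{BDGL} D. Bresch, B. Desjardins, E. Grenier, C.-K. Lin, Low Mach number limit of viscous polytropic flows: formal asymptotics in the periodic case, Stud. Appl. Math. 109 (2002), 125--149.
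\bibitem{Bu} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel, Acta Math. 180 (1998), 1--29.
\bibitem{Da} R. Danchin, Zero Mach number limit in critical spaces for compressible Navier--Stokes equations, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 27--75.
\bibitem{Dat} K. Datchev, Quantitative limiting absorption principle in the semiclassical limit, Geom. Funct. Anal. 24 (2014), 740--747.
\bibitem{DG} B. Desjardins, E. Grenier, Low Mach number limit of viscous compressible flows in the whole space, Proc. R. Soc. Lond. A 455 (1999), 2271--2279.
\bibitem{DS} M. Dimassi, J. Sj\"ostrand, Spectral Asymptotics in the Semi-Classical Limit, Cambridge Univ. Press, 1999.
\bibitem{DrG} T. D. Drivas, D. Glukhovskiy, Geometry of strong forces in continuum mechanics, arXiv:2607.27165.
\bibitem{DZ} S. Dyatlov, M. Zworski, Mathematical Theory of Scattering Resonances, Amer. Math. Soc., 2019.
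\bibitem{JKL} J. Jang, I. Kukavica, L. Li, Mach limits in analytic spaces, J. Differential Equations 299 (2021), 284--332.
\bibitem{JJL} S. Jiang, Q. Ju, F. Li, Incompressible limit of the non-isentropic ideal magnetohydrodynamic equations, arXiv:1301.5126.
\bibitem{JWZ} Q. Ju, J. Wang, J. Zhang, Uniform anisotropic regularity and low Mach number limit of non-isentropic ideal MHD equations with a perfectly conducting boundary, arXiv:2412.09943.
\bibitem{Ke} J. Keir, Slowly decaying waves on spherically symmetric spacetimes and an instability of ultracompact neutron stars, arXiv:1404.7036.
\bibitem{KM} S. Klainerman, A. Majda, Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids, Comm. Pure Appl. Math. 34 (1981), 481--524.
\bibitem{LSW} D. Lafontaine, E. A. Spence, J. Wunsch, For most frequencies, strong trapping has a weak effect in frequency-domain scattering, Comm. Pure Appl. Math. 74 (2021), 2025--2063.
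\bibitem{LNW} F. Li, J. Ni, Y. Wang, Low Mach number limit and optimal time decay rates of the compressible Navier--Stokes-transport system in critical Besov spaces, arXiv:2602.02019.
\bibitem{MS01} G. M\'etivier, S. Schochet, The incompressible limit of the non-isentropic Euler equations, Arch. Ration. Mech. Anal. 158 (2001), 61--90.
\bibitem{MS03} G. M\'etivier, S. Schochet, Averaging theorems for conservative systems and the weakly compressible Euler equations, J. Differential Equations 187 (2003), 106--183.
\bibitem{Ra} J. Ralston, Trapped rays in spherically symmetric media and poles of the scattering matrix, Comm. Pure Appl. Math. 24 (1971), 571--582.
\bibitem{RS} M. Reed, B. Simon, Methods of Modern Mathematical Physics IV, Academic Press, 1978.
\bibitem{S86} S. Schochet, The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit, Comm. Math. Phys. 104 (1986), 49--75.
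\bibitem{Sh} J. Shapiro, Local energy decay for Lipschitz wavespeeds, arXiv:1707.06716.
\bibitem{U} S. Ukai, The incompressible limit and the initial layer of the compressible Euler equation, J. Math. Kyoto Univ. 26 (1986), 323--331.
\end{thebibliography}

\end{document}
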